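# Invariance Principles for Associated Random Fields with Finite Susceptibility

Claude

*Autonomous unpublished manuscript*

**Abstract**

Positively dependent random fields are common in statistical mechanics and spatial statistics. Newman's central limit theorem covers every stationary associated field whose covariances are summable. Newman and Wright strengthened it to an invariance principle in dimensions one and two, and the higher dimensions were left as an open problem. We prove the invariance principle in every dimension, with no further assumption. The proof is a dyadic chaining argument in which monotonicity replaces both martingales and higher moments. It also applies to set-indexed sums and to counting processes. Under the same assumptions we establish Strassen's almost sure invariance principle, and hence the law of the iterated logarithm.

## 1 Introduction

Association is one of the most widely used notions of positive dependence. A family of random variables is *associated* if any two coordinatewise nondecreasing, square-integrable functions of finitely many of its members have nonnegative covariance. The notion arises in reliability (Esary et al., 1967), in ferromagnetism and percolation (Fortuin et al., 1971), and for clustered point processes (Burton and Waymire, 1985). Bulinski and Shashkin (2007) give a full account of its limit theory.

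Let $(X_j)_{j\in\mathbb Z^d}$ be centred, strictly stationary and associated. Newman (1980) proved the central limit theorem under the single assumption of *finite susceptibility*,
$$
\sigma^2=\sum_{j\in\mathbb Z^d}\operatorname{cov}(X_0,X_j)<\infty. \tag{1}
$$
The theorem can fail even when this series diverges slowly (Herrndorf, 1984). Newman and Wright (1981, 1982) showed that (1) also gives convergence of the partial sum process to a Brownian sheet when $d=1$ or $2$. Their martingale-type inequalities do not extend to $d\ge3$, and Newman (1984) posed that case as a problem. Burton and Kim (1988) obtained the conclusion under a higher moment bound on block sums. Bulinski and Keane (1996) obtained it under $2+\epsilon$ moments and polynomial decay of the covariances.

The almost sure theory has a similar gap. Laws of the iterated logarithm were proved by Dabrowski (1985) and by Li and Wang (2008). Strong approximations were proved by Yu (1996) and Balan (2005); see also Bulinski and Shashkin (2007). All of these assume more than (1). To our knowledge, neither Newman's problem nor the almost sure invariance principle has been settled under (1) alone, the latter not even for $d=1$.

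We settle both. Our tightness argument shares its outline with that of Sit, Ying and Yu (2018) for dependent counting processes on a network. Having no martingale, they combine a finite-dimensional central limit theorem with dyadic chaining. They end the chain by using monotonicity to bound the oscillation inside a cell by the increment across that cell plus a deterministic term. Their other links rely on fourth moments, which (1) does not provide. We show that association gives an analogous distributional bound, because a maximum of partial sums is monotone in the *data*. This bound can be used at every link of the chain, so two moments suffice.

Section 2 gives the model, the main results and a variance estimator. Section 3 contains examples, and Section 4 discusses what remains open. The proofs are in the Appendix.

## 2 Methodology

### 2.1 Notation and Model

All sets are bounded Borel subsets of $\mathbb R^d$, and $|A|$ is Lebesgue measure. For $t\in[0,\infty)^d$ put $(0,t]=\prod_r(0,t_r]$. For $j\in\mathbb Z^d$ put $C_j=j+(-1,0]^d$. Let $W$ be Gaussian white noise, so that $W(t)=W((0,t])$ is a Brownian sheet.

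To treat fields and counting processes together, let $\xi$ be a random signed measure with $E\xi(A)=0$ and $E\xi(A)^2<\infty$ for all $A$. Write
$$
X_j=\xi(C_j),\qquad S_j=\xi((0,j]),\qquad Z_n(A)=n^{-d/2}\xi(nA).
$$
A centred lattice field corresponds to
$$
\xi(A)=\sum_j|A\cap C_j|X_j. \tag{2}
$$
A stationary point process $\mathcal N$ on $\mathbb R^d$ with intensity $\lambda$ corresponds to
$$
\xi(A)=\mathcal N(A)-\lambda|A|. \tag{3}
$$

Given a measure $\mu$, an *$\epsilon$-bracket* is a class $\{A:A^-\subset A\subset A^+\}$ with $\mu(A^+\setminus A^-)\le\epsilon^2$. Let $N(\epsilon,\mathcal A,\mu)$ be the least number of $\epsilon$-brackets that cover a class $\mathcal A$. For an exponent $\gamma$ specified below, let
$$
J(\delta,\mathcal A,\mu)=\int_0^\delta\{\log N(\epsilon,\mathcal A,\mu)\}^\gamma\,d\epsilon .
$$
We omit $\mu$ when it is Lebesgue measure. We call $\mathcal A$ *separable* if it has a countable subclass $\mathcal A_0$ such that each indicator $1_A$, $A\in\mathcal A$, is the pointwise limit of a sequence of indicators from $\mathcal A_0$.

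### 2.2 Theory

The results use the following conditions.

**Condition 1.** For any disjoint $A_1,\dots,A_k$, the variables $\xi(A_1),\dots,\xi(A_k)$ are associated.

**Condition 2.** The field $(X_j)$ is strictly stationary and satisfies (1) with $\sigma>0$. Moreover, $\operatorname{var}\xi(A)\le\sigma^2|A|$ for all $A$.

**Condition 3.** For any disjoint $A_1,\dots,A_k$, the vector $(\xi(A_1),\dots,\xi(A_k))$ has the law of a coordinatewise nondecreasing function of a sequence of independent real random variables.

In models (2) and (3), the variance bound in Condition 2 is automatic. Indeed, Condition 1 gives
$$
\operatorname{var}\xi(A)\le\sup_B\operatorname{cov}\{\xi(A),\xi(B)\}=\sum_j\operatorname{cov}\{\xi(A),X_j\}.
$$
In (2) the right side equals $\sigma^2|A|$ by linearity. In (3) it is a translation-invariant measure in $A$ that gives mass $\sigma^2$ to $C_0$, so it again equals $\sigma^2|A|$. For a nonzero lattice field, Conditions 1 and 2 are therefore exactly Newman's assumptions.

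Condition 3 is optional and serves only to enlarge the admissible classes of sets. **We take $\gamma=1$ in general. When Condition 3 holds, we may take $\gamma=1/2$ instead.**

**Theorem 1.** *Assume Condition 1. Let $\delta>0$, and let $\mu$ be a measure on a set $B$ such that $\mu(B)\le\delta^2$ and $\operatorname{var}\xi(A)\le\mu(A)$ for all $A\subset B$. Let $\mathcal A$ be a nonempty countable class of subsets of $B$ with $J=J(\delta,\mathcal A,\mu)<\infty$. Then $M=\sup_{A\in\mathcal A}\xi(A)$ satisfies*
$$
0\le EM\le12J,\qquad \operatorname{var}M\le\delta^2, \tag{4}
$$
*and, for every real $x$,*
$$
\operatorname{pr}(M>12J+\delta+x)\le2\operatorname{pr}\{\xi(B)>x\}. \tag{5}
$$

Consider the rectangles $(0,t]$ inside a box $B=(0,m]$, with $\mu$ absolutely continuous. Cut each axis into $\lceil d\delta^2/\epsilon^2\rceil$ intervals whose slabs have equal mass. This gives, with $\gamma=1$,
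$$
N(\epsilon,\mathcal A,\mu)\le(2d\delta^2/\epsilon^2)^d\quad(\epsilon\le\delta),\qquad J\le d(2+\log 2d)\,\delta. \tag{6}
$$
In model (2) we may always take $\mu(A)=\operatorname{cov}\{\xi(A),\xi(B)\}$, with or without stationarity. Applying (4) to $\xi$ and $-\xi$ shows that every centred, square-integrable, associated array indexed by $1\le j\le m$ in $\mathbb Z^d$ satisfies
$$
\Big(E\max_{1\le j\le m}S_j^2\Big)^{1/2}\le20\,d(2+\log2d)\,(ES_m^2)^{1/2}.
$$
Up to the constant, this extends the maximal inequality of Newman and Wright (1981) to all dimensions.

**Theorem 2.** *Assume Conditions 1 and 2. Let $\mathcal A$ be a separable class of subsets of $(0,1]^d$ with $J(1,\mathcal A)<\infty$. Then $Z_n$ converges weakly in $\ell^\infty(\mathcal A)$ to a version of $\sigma W$ whose paths are uniformly continuous for the distance $|A\triangle A'|$.*

*In particular, for every $d\ge1$ and every centred, strictly stationary, associated field satisfying (1),*
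$$
\{n^{-d/2}S_{\lfloor nt\rfloor}:t\in[0,1]^d\}\to\{\sigma W(t):t\in[0,1]^d\} \tag{7}
$$
*weakly in the uniform norm, and hence in the Skorokhod space.*

**Theorem 3.** *Let $(X_j)_{j\in\mathbb Z^d}$ be centred, strictly stationary and associated, and assume (1). A copy of this field and a Brownian sheet $W$ can be constructed on one probability space so that, almost surely,*
$$
\max_{j\in\{1,\dots,n\}^d}|S_j-\sigma W(j)|=o\{(n^d\log\log n)^{1/2}\}.
$$
*Consequently, $\limsup_n S_{(n,\dots,n)}/(2n^d\log\log n)^{1/2}=\sigma$ almost surely.*

Statement (7) answers Newman's question. Theorem 2 goes beyond Bulinski and Keane (1996) in three ways: i) it needs only two moments; ii) the series (1) may converge arbitrarily slowly; and iii) the index sets need not be rectangles. For example, closed balls and closed polytopes with a bounded number of faces, intersected with the unit cube, have polynomial bracketing numbers and are always admissible.

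Under Condition 3, the entropy requirement is the one that Bass (1985) and Alexander and Pyke (1986) use for *independent* variables. It then admits all closed convex subsets of the square, for which $\log N(\epsilon,\mathcal A)=O(\epsilon^{-1})$ (van der Vaart and Wellner, 1996, Section 2.7).

For $d=1$, Theorem 3 is the theorem of Strassen (1964) with independence replaced by association and (1). Its rate cannot be improved under two moments, even for independent variables (Major, 1976). The strong approximations cited in Section 1 give smaller errors under stronger assumptions.

The proofs have two main ingredients. The first is that a maximum of sums over subsets of $B$ has variance at most $\operatorname{var}\xi(B)$. The underlying monotonicity of maxima was already used by Newman and Wright (1981). We use it to merge cells of the chain while retaining only the *largest expected* maximum, so that the recursion needs no union bound. The second ingredient is that (1) makes the covariance gained at successive dyadic scales summable. This yields summable errors of normal approximation, although no rate is available at any single scale.

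### 2.3 Variance estimators

To use Theorem 2 for inference one needs to estimate $\sigma$. We take a block estimator of the kind studied by Peligrad and Suresh (1995). Let $m=m_n\to\infty$ be integers with $m/n\to0$, and put $k=\lfloor n/m\rfloor$. Partition $(0,km]^d$ into cubes $Q$ of side $m$ and set
$$
\hat\sigma_n=\frac{(\pi/2)^{1/2}}{k^dm^{d/2}}\sum_Q\big|\xi(Q)-(m/n)^d\,\xi((0,n]^d)\big|.
$$
Dropping the subtracted term changes this by $O_p\{(m/n)^{d/2}\}$. Without that term, the mean tends to $\sigma$ by Newman's theorem and boundedness in $L^2$. The variance is at most $\pi\sigma^2/(2k^d)$, because the two functions $\sum_Q\xi(Q)\pm\sum_Q|\xi(Q)|$ are nondecreasing and so have nonnegative covariance. Hence $\hat\sigma_n\to\sigma$ in probability. Under the assumptions of Theorem 2,
$$
\hat\sigma_n^{-1}\sup_{A\in\mathcal A}\big|Z_n(A)-|A|Z_n((0,1]^d)\big|\to\sup_{A\in\mathcal A}\big|W(A)-|A|W((0,1]^d)\big|
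$$
in distribution. The left side can be computed without knowing the mean or the intensity. It therefore gives an asymptotically distribution-free scan test of homogeneity.

## 3 Examples

### 3.1 Ferromagnets

Consider the plus state of an Ising model on $\mathbb Z^d$ with translation-invariant, summable, nonnegative couplings. By the inequality of Fortuin et al. (1971), the conditional probability that a spin is $+1$, given finitely many others, is nondecreasing in those spins. Sampling the spins one at a time from independent uniform variables therefore verifies Condition 3. Theorems 2 and 3 apply to the centred spins, with $\gamma=1/2$, whenever the susceptibility is finite. No mixing estimate is needed.

### 3.2 A recurrent event example

Let $\mathcal N$ be a Poisson cluster process. Its centres have intensity $\lambda_0$, and its independent, identically distributed clusters have size $\Xi$ with $0<E\Xi^2<\infty$. The vector of counts in $A_1,\dots,A_k$ is $\sum_{v\ne0}vP_v$, where $P_v$ is the number of clusters with count vector $v$. The $P_v$ are independent Poisson variables, so Conditions 1 and 3 hold. Campbell's formula gives Condition 2 with $\sigma^2=\lambda_0E\Xi^2$.

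This includes the linear Hawkes process with branching ratio $\rho<1$, for which $\sigma^2=\lambda_0/(1-\rho)^3$. No tail condition on the excitation kernel is required.

## 4 Discussion

The assumptions of Newman's central limit theorem suffice for both the weak and the almost sure invariance principle, in every dimension. Theorem 1 uses neither stationarity nor a distance between sites, so it also applies to associated variables on the nodes of a network.

We have not proved that $\gamma=1/2$ is admissible without Condition 3. This matters only for large classes of sets and does not affect (7) or Theorem 3.

For $d\ge2$, Theorem 3 normalizes by the volume of the surrounding cube. A law of the iterated logarithm that normalizes every $S_j$ by its own volume requires more than two moments, even under independence (Wichura, 1973).

## Appendix

We first prove the maximal inequality and tightness, and then the strong approximation. Each condition holds for $-\xi$ if it holds for $\xi$. Whenever (1) is assumed, we normalize to $\sigma=1$; if $\sigma=0$, the field vanishes and there is nothing to prove.

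For a nonempty finite class $\mathcal A$, put
$$
m(\mathcal A)=E\max_{A\in\mathcal A}\xi(A),\qquad \Gamma(\mathcal A)=\bigcup_{A\in\mathcal A}A\ \setminus\bigcap_{A\in\mathcal A}A .
$$
When finitely many sets are under discussion, "nondecreasing" means nondecreasing as a function of the values of $\xi$ on the atoms they generate. These values are associated by Condition 1.

**Lemma 4 (Merging).** *Assume Condition 1. Let $\mathcal A=\mathcal A_1\cup\dots\cup\mathcal A_N$, where the classes are finite and nonempty, and let $s^2=\operatorname{var}\xi\{\Gamma(\mathcal A)\}$. Then*
$$
m(\mathcal A)\le\max_i m(\mathcal A_i)+3s(\log N)^\gamma .
$$

*Proof.* Assume $N\ge2$. Write $\Gamma=\Gamma(\mathcal A)$, $S=\xi(\Gamma)$ and
$$
F_i=\max_{A\in\mathcal A_i}\xi(A\cap\Gamma)-m(\mathcal A_i).
$$
The set $A\setminus\Gamma$ is the same for all $A\in\mathcal A$, and $\xi$ is centred. Hence $EF_i=0$, and it suffices to show that $E\max_iF_i\le3s(\log N)^\gamma$.

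Call $F$ a *part* of $S$ if both $F$ and $S-F$ are nondecreasing. Each $F_i$ is a part, since $S-F_i=\min_{A\in\mathcal A_i}\xi(\Gamma\setminus A)+m(\mathcal A_i)$. The maximum of two parts is again a part.

*The case $\gamma=1$.* If $F$ and $F'$ are parts, then $S+(F-F')$ and $S-(F-F')$ are nondecreasing. Their covariance is nonnegative, which says that $\operatorname{var}(F-F')\le s^2$. Therefore
$$
E\max(F,F')=\tfrac12\big(EF+EF'+E|F-F'|\big)\le\max(EF,EF')+s/2 .
$$
Merging in pairs gives $E\max_iF_i\le\lceil\log_2N\rceil s/2\le3s\log N$.

*The case $\gamma=1/2$.* By Condition 3, we may regard $F_i$ and $S-F_i$ as nondecreasing functions of independent real variables $\zeta_1,\zeta_2,\dots$. Let $\mathcal G_t=\sigma(\zeta_1,\dots,\zeta_t)$. Let $F^{(t)}$ be $F$ with $\zeta_t$ replaced by an independent copy $\zeta_t'$, and put
$$
\nabla_tF=E(F-F^{(t)}\mid\mathcal G_t,\zeta_t'),\qquad D_tF=E(\nabla_tF\mid\mathcal G_t).
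$$
The $D_tF$ are the Doob martingale differences of $F$, and $E(\nabla_tF)^2=2E(D_tF)^2$.

Both $\nabla_tF_i$ and $\nabla_t(S-F_i)$ are nonnegative when $\zeta_t\ge\zeta_t'$, and both are nonpositive otherwise. Thus $|\nabla_tF_i|\le|\nabla_tS|$, and
$$
(D_tF_i)^2\le V_t:=E\{(\nabla_tS)^2\mid\mathcal G_t\}\quad\text{for every }i.
$$
The variable $V=\sum_t\{V_t+E(V_t\mid\mathcal G_{t-1})\}$ has mean $4s^2$.

We now use the exponential supermartingale of Bercu and Touati (2008). Since $e^{x-x^2/2}\le1+x+x^2/2$ for all real $x$, we have for $\beta>0$
$$
E\{\exp(\beta D_tF_i-\beta^2V_t/2)\mid\mathcal G_{t-1}\}\le\exp\{\beta^2E(V_t\mid\mathcal G_{t-1})/2\}.
$$
Iteration and Fatou's lemma give $E\exp(\beta F_i-\beta^2V/2)\le1$. Summing over $i$ and applying Jensen's inequality,
$$
E\max_iF_i\le\beta^{-1}\log N+2\beta s^2 .
$$
The infimum over $\beta$ is $s(8\log N)^{1/2}$. ∎

*Proof of Theorem 1.* Suppose first that $\mathcal A$ is finite. Put $\epsilon_k=2^{-k}\delta$. Let $m_k$ be the largest value of $m(\mathcal A')$ over nonempty $\mathcal A'\subset\mathcal A$ with $\mu\{\Gamma(\mathcal A')\}\le\epsilon_k^2$. Then $m_0=EM\ge0$. Also $m_k=0$ for large $k$, because only subclasses with $\mu\{\Gamma(\mathcal A')\}=0$ then remain.

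Split a subclass counted in $m_k$ according to a minimal cover of $\mathcal A$ by $\epsilon_{k+1}$-brackets. Lemma 4 gives
$$
m_k\le m_{k+1}+3\epsilon_k\{\log N(\epsilon_{k+1},\mathcal A,\mu)\}^\gamma .
$$
Since $\epsilon_k=4(\epsilon_{k+1}-\epsilon_{k+2})$, summation yields $EM\le12J$.

Both $M$ and $R=\xi(B)-M=\min_{A}\xi(B\setminus A)$ are nondecreasing. Hence $\operatorname{var}M+\operatorname{var}R\le\operatorname{var}\xi(B)\le\delta^2$, which completes (4).

Since $ER\ge-12J$, Cantelli's inequality gives $\operatorname{pr}(R\ge-12J-\delta)\ge1/2$. By association,
$$
\operatorname{pr}\{\xi(B)>x\}\ge\operatorname{pr}(M>12J+\delta+x)\operatorname{pr}(R\ge-12J-\delta).
$$
This proves (5). For countable $\mathcal A$, exhaust it by finite subclasses and use monotone convergence and Fatou's lemma. ∎

**Lemma 5 (Tightness).** *Under the assumptions of Theorem 2, the finite-dimensional distributions of $Z_n$, indexed by all Borel subsets of $(0,1]^d$, converge to those of $W$. Moreover, for every $\eta>0$ there is a finite partition $\mathcal A=\bigcup_i\mathcal A_i$ such that, in outer probability,*
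$$
\limsup_{n\to\infty}\operatorname{pr}\Big\{\max_i\sup_{A,A'\in\mathcal A_i}|Z_n(A)-Z_n(A')|>\eta\Big\}<\eta .
$$

*Proof.* The theorem of Newman (1980) states that, for a centred, strictly stationary, associated field satisfying (1), the variables $m^{-d/2}\xi(mz+(0,m]^d)$, $z\in\mathbb Z^d$, converge jointly as $m\to\infty$ to independent $N(0,\sigma^2)$ variables.

Let $Q\subset(0,1]^d$ be a dyadic cube of side $2^{-p}$. Then $nQ$ differs from the corresponding block of side $m=\lfloor n2^{-p}\rfloor$ by a set of volume $o(n^d)$. By Condition 2, the first claim follows for finite unions of dyadic cubes. It extends to Borel sets because such unions approximate them in measure, and $E\{Z_n(A)-Z_n(A')\}^2\le|A\triangle A'|$ for all $n$.

For the second claim, cover $\mathcal A$ by $N(\delta,\mathcal A)$ $\delta$-brackets with endpoints $A_i^-\subset A_i^+\subset(0,1]^d$. Let $\mathcal A_{0,i}$ be the part of $\mathcal A_0$ in the $i$th bracket, and discard the empty parts. Every $A\in\mathcal A$ is the pointwise limit of a sequence from a single $\mathcal A_{0,i}$. Assign $A$ to $\mathcal A_i$ for the first such $i$. By dominated convergence, the oscillation of $Z_n$ on $\mathcal A_i$ is at most $2M_{n,i}$, where
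$$
M_{n,i}=\sup_{A\in\mathcal A_{0,i}}|Z_n(A\setminus A_i^-)| .
$$
Apply (5) to $\pm Z_n$, with $B=A_i^+\setminus A_i^-$ and Lebesgue measure. Removing a fixed set from every member of a class does not increase its bracketing numbers. With the first claim, this gives for $x>0$
$$
\limsup_n\operatorname{pr}\Big\{\max_iM_{n,i}>12J(\delta,\mathcal A)+\delta+x\Big\}\le4N(\delta,\mathcal A)\,e^{-x^2/(2\delta^2)}.
$$
As $\delta\to0$, we have $\delta\{\log N(\delta,\mathcal A)\}^\gamma\le J(\delta,\mathcal A)\to0$. For either value of $\gamma$, this implies $\delta^2\log N(\delta,\mathcal A)\to0$. Take $x=\eta/4$ and then $\delta$ small. ∎

*Proof of Theorem 2.* Convergence of the finite-dimensional distributions and the partition property in Lemma 5 imply weak convergence in $\ell^\infty(\mathcal A)$ to a tight limit (van der Vaart and Wellner, 1996, Theorems 1.5.4 and 1.5.6). A tight centred Gaussian limit has uniformly continuous paths for its $L^2$ distance (ibid., Example 1.5.10).

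The rectangles $(0,t]$ form a separable class, with $J(1,\mathcal A)<\infty$ by (6). Statement (7) follows because $n^{-d/2}S_{\lfloor nt\rfloor}=Z_n((0,\lfloor nt\rfloor/n])$ and $\lfloor nt\rfloor/n\to t$ uniformly. ∎

The next lemma is a form of Newman's (1980) covariance inequality; see also Christofides and Vaggelatou (2004). We include the short proof.

**Lemma 6 (Comparison).** *Let $T_1,\dots,T_r$ be associated and square-integrable, and let $T_1^*,\dots,T_r^*$ be independent with the same marginal laws. Let $\Phi\in C^2(\mathbb R^r)$ have bounded gradient, with $|\partial_k\partial_l\Phi|\le c_{kl}$ for $k<l$. Then*
$$
|E\Phi(T)-E\Phi(T^*)|\le\sum_{k<l}c_{kl}\operatorname{cov}(T_k,T_l).
$$

*Proof.* Take $T^*$ independent of $T$, and replace $T_k$ by $T_k^*$ in the order $k=1,\dots,r$. Given $T_1^*,\dots,T_{k-1}^*$, the $k$th difference of expectations is
$$
\int\operatorname{cov}\big\{1(T_k>t),\ \partial_k\Phi(T_1^*,\dots,T_{k-1}^*,t,T_{k+1},\dots,T_r)\big\}\,dt .
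$$
The functions $\sum_{l>k}c_{kl}T_l\pm\partial_k\Phi$ are nondecreasing in $T_{k+1},\dots,T_r$. So the integrand is bounded in absolute value by $\sum_{l>k}c_{kl}\operatorname{cov}\{1(T_k>t),T_l\}$. This bound integrates to $\sum_{l>k}c_{kl}\operatorname{cov}(T_k,T_l)$. ∎

From now on we work in model (2) under Conditions 1 and 2. Let $R_0=(0,1]^d$, and obtain $R_{i+1}$ from $R_i$ by doubling one side, taking the coordinates in cyclic order. Thus $|R_i|=2^i$ and $R_{kd}=(0,2^k]^d$. Put
$$
U_i=\xi(R_i),\qquad v_i=2^{-i}\operatorname{var}U_i\le1 .
$$
For $j\le i$, the box $R_i$ is tiled by $2^{i-j}$ lattice translates of $R_j$. Summing over unordered pairs of distinct tiles,
$$
\sum_{\{R,R'\}}\operatorname{cov}\{\xi(R),\xi(R')\}=2^{i-1}(v_i-v_j). \tag{8}
$$
In particular, $v_i$ is nondecreasing.

For independent variables, summable errors of normal approximation with a truncated variance go back to Friedman et al. (1966). The following is an analogue under association.

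**Lemma 7 (Summable normal approximation).** *Let $G$ be standard normal, and put $a_i=(2^i\log i)^{1/2}$ for $i\ge3$. There are $\tau_i\in[0,1]$ with $\tau_i\to1$ such that $\sum_i\Delta_i<\infty$, where*
$$
\Delta_i=\sup_g\big|Eg(U_i/a_i)-Eg(\tau_i2^{i/2}G/a_i)\big|
$$
*and $g$ ranges over the $C^3$ functions whose first three derivatives are bounded by one in absolute value.*

*Proof.* It suffices to consider $i\ge64$. Put $\ell_i=\lceil4\log_2i\rceil$, so that $\ell_i\le i/2$ and $2^{-\ell_i/2}\le i^{-2}$.

**Step 1: Independent blocks.** The variable $U_i$ is a sum of $2^{\ell_i}$ associated copies of $U_{i-\ell_i}$. By Lemma 6 and (8), making these copies independent changes $Eg(U_i/a_i)$ by at most
$$
\frac{v_i-v_{i-\ell_i}}{2\log i}. \tag{9}
$$
The increment $v_{j+1}-v_j$ occurs in (9) only if $i-\ell_i\le j<i$. This forces $i\le2j$, and hence $j<i\le j+\ell_{2j}$. The total weight of that increment is thus at most $\ell_{2j}/\{2\log(j+1)\}$, which is bounded in $j$. So (9) is summable in $i$.

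**Step 2: Truncated third moments.** Let $w(x)=\max(0,1-\big||x|-1\big|)$, and define $\psi$ by $\psi''=w$ and $\psi(0)=\psi'(0)=0$. The function $w$ is 1-Lipschitz, and $w(x)\le|x|1(|x|\le2)$. Consequently
$$
\sum_{i\ge0}w(2^{-i/2}z)\le7\quad\text{for all real }z. \tag{10}
$$
Also $\psi(x)\ge\min(|x|^3,|x|)/6$ by convexity. Put
$$
e_{i,j}=2^{i-j}E\psi(2^{-i/2}U_j),\qquad \Lambda_i=e_{i,i-\ell_i}.
$$
We claim that $\sum_i\Lambda_i<\infty$.

Write $U_{j+1}=U_j+U_j'$ as the sum over the two halves of $R_{j+1}$, and set
$$
K_j(x,y)=\operatorname{cov}\{1(U_j>x),1(U_j'>y)\}\ge0 .
$$
Let $U_j^*$ be an independent copy of $U_j$, and put $a=2^{-i/2}$. Hoeffding's identity gives $\iint K_j=\operatorname{cov}(U_j,U_j')=2^j(v_{j+1}-v_j)$, and
$$
E\psi(aU_j+aU_j')-E\psi(aU_j+aU_j^*)=a^2\iint w\{a(x+y)\}K_j(x,y)\,dx\,dy .
$$

Next let $Y$ and $Y'$ be independent, centred and square-integrable. The function $x\mapsto E\psi(x+Y')-\psi(x)$ has second derivative bounded by $E|Y'|$. Taylor's formula at zero therefore gives
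$$
E\psi(Y+Y')\le E\psi(Y)+E\psi(Y')+\tfrac12EY^2\,E|Y'| .
$$
Take $Y=aU_j$ and $Y'=aU_j^*$, and recall that $EU_j^2\le2^j$. The last two displays yield
$$
e_{i,j+1}\le e_{i,j}+\tfrac14\,2^{(j-i)/2}+2^{-j-1}\iint w\{2^{-i/2}(x+y)\}K_j(x,y)\,dx\,dy .
$$
The initial value is $e_{i,0}=E\{U_0^2\int_0^1(1-t)w(2^{-i/2}tU_0)\,dt\}$. Sum over $j<i-\ell_i$ and then over $i$, using (10):
$$
\sum_i\Lambda_i\le\tfrac72v_0+\sum_ii^{-2}+\tfrac72\sum_j(v_{j+1}-v_j)<\infty .
$$

**Step 3: Normal replacement.** Let $Y=2^{-i/2}U_{i-\ell_i}$ and $\tau_i^2=2^{\ell_i}E\{Y^21(|Y|\le1)\}\le1$. Newman's theorem gives $2^{\ell_i/2}Y\to G$ in distribution. Since $\ell_i\to\infty$, it follows that $\tau_i\to1$.

For $g$ as in the statement and any real $z$,
$$
\big|g(z+Y)-g(z)-g'(z)Y-\tfrac12g''(z)Y^21(|Y|\le1)\big|\le12\psi(Y).
$$
Replace the $2^{\ell_i}$ independent copies of $Y$, one at a time, by independent centred normal variables of variance $2^{-\ell_i}\tau_i^2$. The expectation of $g$ of their sum changes by at most $12\Lambda_i+2^{-\ell_i/2}$ in total. Apply this to the function $x\mapsto g\{x/(\log i)^{1/2}\}$, which belongs to the same class. It follows that $\Delta_i$ is at most (9) plus $12\Lambda_i+i^{-2}$, and this is summable. ∎

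*Proof of Theorem 3.* We bound the covariances between large blocks, couple those blocks to white noise, and then fill in the remaining indices using Theorem 1.

Put $b_k=(2^{kd}\log k)^{1/2}$ and $H_k=(0,2^k]^d\setminus(0,2^{k-1}]^d$. For $p\ge1$ and $k\ge p+3$, let $\mathcal Q_k(p)$ be the partition of $(0,2^k]^d$ into $2^{pd}$ cubes of side $2^{k-p}$. For each such cube $Q$, the variable $\xi(Q)$ has the law of $U_{(k-p)d}$. Also $a_{(k-p)d}\le Cb_k$. Here and below, $C$ denotes a constant depending only on $d$.

**Step 1: Summable covariances.** Define
$$
\kappa_k=\sum_{1\le l<k}2^{-(l+k)d/2}\operatorname{cov}\{\xi(H_l),\xi(H_k)\}.
$$
By (8), the term $l=k-1$ is at most $C(v_{kd}-v_{(k-1)d})$. If $l\le k-2$, lattice points of $H_l$ and $H_k$ are at sup-norm distance in $(2^{k-2},2^k]$. The covariance is then at most $2^{ld}u_k$, where
$$
u_k=\sum_{2^{k-2}<\|j\|_\infty\le2^k}\operatorname{cov}(X_0,X_j),\qquad \sum_ku_k\le2 .
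$$
Hence $\kappa_k\le C(v_{kd}-v_{(k-1)d}+u_k)$. By telescoping and Lemma 7, for each fixed $p$ the numbers
$$
r_k(p)=\kappa_k+(v_{kd}-v_{(k-p)d})+\Delta_{(k-p)d}
$$
are summable in $k$.

**Step 2: Coupling on a grid.** Let $\lambda_p=2^{p(d+1)}$. Choose $k_1<k_2<\cdots$ so that $k_p\ge2^{pd}+p+3$ and
$$
\sum_{k\ge k_p}\lambda_p^4r_k(p)\le2^{-p},\qquad \sup_{k\ge k_p}\{1-\tau_{(k-p)d}\}\le1/\lambda_p. \tag{11}
$$
Put $p_k=p$ for $k_p\le k<k_{p+1}$, and $h_k=b_k/\lambda_{p_k}$. For $k\ge k_1$, the *blocks of level $k$* are the cubes of $\mathcal Q_k(p_k)$ that lie in $H_k$. They partition $H_k$, and there are at most $2^{p_kd}\le k$ of them. List all blocks in order of level.

Take independent variables $\eta_Q$, independent of $\xi$ and $W$, with a fixed smooth density supported in $[-1,1]$. For a block $Q$ of level $k$, set
$$
Y_Q=\xi(Q)+h_k\eta_Q,\qquad Y_Q'=\tau_{(k-p_k)d}W(Q)+h_k\eta_Q .
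$$
We bound the total variation distance between the laws of these two sequences, restricted to levels at least $k^*$. It is enough to give a bound that is uniform over finite sets of such blocks.

For a Borel set $D$ in the corresponding Euclidean space, put $\Phi(t)=\operatorname{pr}\{(t_Q+h_k\eta_Q)_Q\in D\}$. Differentiating the densities gives $|\partial_Q\partial_{Q'}\Phi|\le C/(h_lh_k)$ for distinct blocks of levels $l\le k$. Moreover, $1/(h_lh_k)\le\lambda_{p_k}^22^{-(l+k)d/2}$. By Lemma 6 and (8), making the $\xi(Q)$ independent therefore costs at most
$$
C\sum_{k\ge k^*}\lambda_{p_k}^2\big(\kappa_k+v_{kd}-v_{(k-p_k)d}\big)
$$
in total variation.

For a single block of level $k$ and a Borel set $D\subset\mathbb R$, the function $x\mapsto\operatorname{pr}(a_{(k-p_k)d}\,x+h_k\eta_Q\in D)$ has its first three derivatives bounded by $C\lambda_{p_k}^3$. So the laws of $Y_Q$ and $Y_Q'$ are within $C\lambda_{p_k}^3\Delta_{(k-p_k)d}$ in total variation. Summing over the blocks, the distance between the two restricted sequences is at most
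$$
C\sum_{k\ge k^*}\lambda_{p_k}^4r_k(p_k).
$$
By (11), this tends to zero as $k^*\to\infty$.

We now use the maximal coupling theorem of Goldstein (1979); see also Thorisson (2000, Chapter 4). It states that two real random sequences can be coupled to agree eventually, almost surely, if the total variation distance between the laws of their tails tends to zero. Couple $Y$ and $Y'$ in this way. Using regular conditional distributions, adjoin the field and its noise variables to $Y$, and the Brownian sheet and its own noise variables to $Y'$.

By the Borel–Cantelli lemma, $|W(Q)|\le3b_k$ for every block of every sufficiently large level $k$. Together with $Y_Q=Y_Q'$ and (11), this gives $|\xi(Q)-W(Q)|\le5h_k$ eventually. The errors of level $k$ thus add up to at most $5\cdot2^{-p_k}b_k$.

Fix $p$ and let $k\ge k_p+p$. Each cube of $\mathcal Q_k(p)$ is a union of blocks of level at most $k$, possibly together with the fixed cube $(0,2^{k_1-1}]^d$. Since $p_l\to\infty$ and $b_l$ grows geometrically, almost surely
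$$
\max_{Q\in\mathcal Q_k(p)}|\xi(Q)-W(Q)|\le O(1)+5\sum_{l=k_1}^k2^{-p_l}b_l=o(b_k). \tag{12}
$$

**Step 3: Oscillation between grid points.** Keep $p$ fixed. For a cube $(z,z']\in\mathcal Q_k(p)$, put $B=(0,z']\setminus(0,z]$. This is a union of cubes of $\mathcal Q_k(p)$, and $|B|\le d2^{-p}2^{kd}$.

Let $x=4(d2^{-p})^{1/2}$, and choose a smooth $g$ with $1(y>x)\le g(y)\le1(y>x/2)$. In $Eg\{\pm\xi(B)/b_k\}$, first make the cubes independent by Lemma 6. Then replace them one at a time by the normal variables of Lemma 7. This gives
$$
\operatorname{pr}\{\pm\xi(B)>xb_k\}\le\exp\Big(-\frac{x^2b_k^2}{8|B|}\Big)+C_pr_k(p)\le k^{-2}+C_pr_k(p),
$$
where $C_p$ does not depend on $k$.

Apply (5) to the sets $(0,j]\setminus(0,z]\subset B$, for lattice points $j\in(z,z']$, with $\delta=2^{kd/2}$. By (6), $12J+\delta\le C2^{kd/2}$, which is $o(b_k)$. Hence
$$
\operatorname{pr}\Big\{\max_{j\in(z,z']}|S_j-S_z|>xb_k+C2^{kd/2}\Big\}\le4k^{-2}+4C_pr_k(p).
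$$
The right side remains summable in $k$ after a union bound over the $2^{pd}$ cubes. The same estimate holds for $W$, because independent standard normal variables satisfy Conditions 1 and 2. The Borel–Cantelli lemma and (12) now give
$$
\limsup_{k\to\infty}\ b_k^{-1}\max_{j\in\{1,\dots,2^k\}^d}|S_j-W(j)|\le8(d2^{-p})^{1/2}\quad\text{almost surely}.
$$
The coupling does not depend on $p$, so we may let $p\to\infty$. For $2^{k-1}<n\le2^k$ we have $b_k=O\{(n^d\log\log n)^{1/2}\}$, which proves the approximation.

The last assertion follows from the law of the iterated logarithm for Brownian motion, since $W(n,\dots,n)$ is a Brownian motion observed at the times $n^d$. ∎
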